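\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\RCA}{\mathsf{RCA}_0}
\newcommand{\WKL}{\mathsf{WKL}_0}
\newcommand{\ACA}{\mathsf{ACA}_0}
\newcommand{\ATR}{\mathsf{ATR}_0}
\newcommand{\NH}{\mathsf{NH}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\uh}{{\upharpoonright}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\three}{\mathbf{3}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\newtheorem*{statement}{Statement}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{repA}{Main Theorem \ref{thm:three}}
\newtheorem*{repB}{Main Theorem \ref{thm:structure}}

\title{Better quasi-orders and arithmetical transfinite recursion: a Hardy-like coding}
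\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the statement ``the antichain with three elements is a better quasi-order'' is equivalent to $\ATR$ over $\RCA$, which answers a question of Marcone. More generally, if $\ATR$ fails, then a partial order is a better quasi-order exactly when it is a well-ordered sum of antichains with at most two elements. The proof approximates a jump hierarchy by a Hardy-like recursion along an infinite set.
\end{abstract}

\section{Introduction}

Better quasi-orders (bqos) were introduced by Nash-Williams~\cite{nw} as a strengthening of well quasi-orders that survives infinitary operations. They are the main tool in Laver's proof of Fra\"iss\'e's conjecture~\cite{laver}. A quasi-order~$Q$ is a bqo if, for every continuous map $F$ from the infinite subsets of~$\NN$ to the discrete space~$Q$, some set~$X$ satisfies $F(X) \leq F(X \setminus \{\min X\})$. Even for finite~$Q$, the usual proof of this property relies on the clopen Ramsey theorem, which is equivalent to arithmetical transfinite recursion ($\ATR$); see Simpson~\cite[Section V.9]{simpson}.

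Marcone~\cite{marcone05} proved in $\RCA$ that the antichain with two elements is a bqo. He asked for the strength of the same statement for the antichain~$\three$ with three elements, and the question appears in Montalb\'an's list of open problems~\cite{montalban}. Freund~\cite{freund} proved that it implies $\ACA^+$, that is, the existence of $\omega$-jumps. He reached $\ATR$ under the stronger hypothesis that $\three$ is a $\Delta^0_2$-bqo, in which $F$ need not be continuous. Freund, Marcone, Pakhomov and Sold\`a~\cite{fmps} then studied the disjoint union $1 \oplus 2$ of a point and a two-element chain. They showed that the finite partial orders which $\ACA$ proves to be bqo are the linear sums of antichains with at most two elements. We know of no earlier lower bound beyond $\ACA^+$ for any finite order.

We show that the classical upper bound is optimal.

\begin{maintheorem}\label{thm:three}
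The following are equivalent over $\RCA$.
\begin{itemize}
\item[(1)] $\ATR$.
\item[(2)] $\three$ is a bqo.
\item[(3)] $1 \oplus 2$ is a bqo.
\item[(4)] The disjoint union of two bqos is a bqo.
\item[(5)] The product of two bqos is a bqo.
\end{itemize}
\end{maintheorem}

Our second result describes all bqos, finite or infinite, in the absence of $\ATR$. A \emph{fork} in a quasi-order is a triple $(x,y,z)$ such that $x$ is incomparable with both $y$ and~$z$, and $z \not\leq y$. A partial order has no fork iff it contains neither $\three$ nor $1 \oplus 2$, iff it is a linear sum of antichains with at most two elements.

\begin{maintheorem}[$\RCA$]\label{thm:structure}
If $\ATR$ fails, then a quasi-order is a bqo iff it is well-founded and has no fork.
\end{maintheorem}

Thus, for each finite~$Q$, the statement ``$Q$ is a bqo'' is either provable in $\RCA$ or equivalent to $\ATR$. We extend this dichotomy to finite directed graphs (Corollary~\ref{cor:digraphs}). We also deduce that Higman's theorem for bqos implies $\ATR$ (Corollary~\ref{cor:higman}), and that the definitions of bqo by blocks and by barriers agree over $\RCA$ (Corollary~\ref{cor:blocks}). The latter was proved over $\WKL$ by Cholak, Marcone and Solomon~\cite{cms}.

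Our construction resembles the Hardy-like hierarchy
$$h_\alpha(x) = h_{\{\alpha\}(x)}(h(x))$$
with which Le Hou\'erou and Patey~\cite{lp} analyze the $\alpha$-large sets of Ketonen and Solovay~\cite{ks}. Here $h$ is the successor function of a set, so each descent of the ordinal costs one shift of the set. Their main tool is that the canonical evaluation lasts at least as long as the other evaluation orders. We use a recursion of similar form for the Turing jump: a level of a jump hierarchy is guessed on~$X$ from the guesses for lower levels on the shifts of~$X$. The canonical descent bounds every branch of the recursion, so the guesses are continuous. Since we need arbitrary well-orders, we prove the required bound directly instead of using the theorems of~\cite{lp}, which concern ordinals below~$\epsilon_0$.

Using the elements of a large set as time bounds for iterated jumps is a known technique; see Clote~\cite{clote} and Carlucci, Volpi and Zdanowski~\cite{cvz}. These works decode the jumps from a homogeneous set. Our guesses are correct as soon as they stabilize along the shifts of one set. If the hierarchy does not exist, they must therefore keep changing along every set, and the positions of the changes serve as markers from which we color the shift graph. The passage from markers to colorings comes from Borel combinatorics; see Miller~\cite{miller}, Di Prisco and Todor\v{c}evi\'c~\cite{dt} and, for homomorphisms to directed graphs, Greb\'ik and Higgins~\cite{gh}.

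Section~\ref{sec:shift} contains the combinatorics of markers. Section~\ref{sec:largeness} defines the Hardy-like approximation, and Section~\ref{sec:bqo} combines the two to prove the main theorems.

\section{The shift graph}\label{sec:shift}

We work in $\RCA$ unless another theory is indicated. Sets are identified with their increasing enumerations $X = \{x_0 < x_1 < \cdots\}$. The letters $X, Y, Z$ denote infinite sets and $s, t$ denote finite sets. We write $s \sqsubseteq t$ if $s$ is an initial segment of~$t$. The \emph{shift}~$S$ deletes the least element of a set, with $S\emptyset = \emptyset$.

\begin{definition}
A \emph{block} on an infinite set~$U$ is a set~$B$ of non-empty finite subsets of~$U$ such that every infinite $X \subseteq U$ has exactly one initial segment in~$B$. It is a \emph{barrier} if no element of~$B$ is a proper subset of another.
\end{definition}

If $f$ is a function on~$B$ and $X \subseteq U$, we write $f(X)$ for the value of~$f$ at the initial segment of~$X$ in~$B$. A \emph{homomorphism} from~$B$ to a directed graph $(G, \to)$ is a map $f : B \to G$ such that $f(X) \to f(SX)$ for every infinite $X \subseteq U$.

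\begin{statement}[No homomorphism]
For a directed graph~$G$, $\NH(G)$ asserts that no barrier admits a homomorphism to~$G$.
\end{statement}

The usual definition of a bqo in reverse mathematics~\cite{marcone05} is $\NH(Q, \not\leq)$, where $x \to y$ means $x \not\leq y$.

\subsection{Local maps}

\begin{definition}
A \emph{local map} is a function~$F$ from finite sets to $\NN \cup \{\uparrow\}$ such that $F(t) = F(s)$ whenever $s \sqsubseteq t$ and $F(s) \neq {\uparrow}$. We say that $s$ \emph{decides}~$F$ if $F(s) \neq {\uparrow}$. In that case, we let $F(X) = F(s)$ for every $X \sqsupseteq s$. The map is \emph{total} if $F(X)$ is defined for every infinite~$X$. A \emph{clopen set} is a total local map with values in $\{0,1\}$, read as a characteristic function.
\end{definition}

By $\Sigma^0_1$ bounding, a value computed from finitely many values of total local maps at shifts of~$X$ is again given by a total local map.

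To obtain barriers, we use Marcone's smoothing construction~\cite{marcone94}; see also~\cite{cms}. Given a local map~$F$, let $T_F$ consist of $\emptyset$ and of all~$s$ for which some~$t$ with $|t| = |s|$ and $\forall j < |s|\ (t_j \leq s_j)$ does not decide~$F$. The search for~$t$ is bounded, so $T_F$ exists. It is a tree under~$\sqsubseteq$.

\begin{lemma}\label{lem:barrier}
Let $F$ be a local map.
\begin{itemize}
\item[(1)] If $T_F$ has no infinite path, then there is a barrier on~$\NN$ all of whose elements decide~$F$.
\item[(2)] ($\ACA$) If $F$ is total, then $T_F$ has no infinite path.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Let $B$ be the set of $\sqsubseteq$-minimal finite sets outside~$T_F$. It is a block on~$\NN$ and its elements decide~$F$. Suppose that $s \subsetneq t$ both belong to~$B$. The initial segment $t'$ of~$t$ of size~$|s|$ is proper, so $t' \in T_F$. Since $t'_j \leq s_j$ for all $j < |s|$, we get $s \in T_F$, a contradiction.

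(2) If $X$ is a path through~$T_F$, then the sets~$t$ which do not decide~$F$ and satisfy $\forall j < |t|\ (t_j \leq x_j)$ form an infinite, finitely branching tree. K\"onig's lemma gives an infinite set on which $F$ is undefined.
\end{proof}

\subsection{Separated sets}

\begin{definition}
Let $r \geq 1$. A clopen set~$M$ is \emph{$r$-separated} if $X \in M$ implies $S^jX \notin M$ for all $1 \leq j \leq r$.
\end{definition}

The next lemma merges infinitely many separated sets into one, by giving priority to the smaller index whenever two of them are visited at nearby positions.

\begin{lemma}[Merging]\label{lem:merging}
Let $(E_i)_{i \in \NN}$ be a sequence of $r$-separated clopen sets. There is an $r$-separated clopen set~$M$ with the following property: if $S^nX \in E_i$ and $n \geq r(i+1)$, then $S^kX \in M$ for some~$k$ such that
$$n - r(i+1) \leq k \leq n + ri.$$
If every set of size~$2$ decides every~$E_i$, then every set of size $2r+2$ decides~$M$.
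\end{lemma}
\begin{proof}
Let $g(X)$ be the least $i < x_0$ such that $X \in E_i$, and let $g(X) = \infty$ if there is none. Put $X \in M$ iff
$$g(S^rX) < \infty \quad \text{and} \quad g(S^rX) \leq g(S^jX) \text{ for all } j \leq 2r.$$
This defines a clopen set which satisfies the last assertion.

Suppose that $X \in M$ and $S^jX \in M$, where $1 \leq j \leq r$. Then $g(S^rX) \leq g(S^{r+j}X) \leq g(S^rX) < \infty$. Hence $S^rX$ and $S^{r+j}X$ belong to the same~$E_i$, which is impossible. So $M$ is $r$-separated.

Suppose now that $S^nX \in E_i$ and $n \geq r(i+1)$. As $x_n \geq n > i$, we have $g(S^nX) \leq i$. Starting from~$n$, move from the current position~$m$ to a position~$m'$ with $|m - m'| \leq r$ and $g(S^{m'}X) < g(S^mX)$, as long as there is one. After at most $i$~moves, we stop at some~$m$ with $|m - n| \leq ri$. In particular $m \geq r$, and $k = m - r$ is as required.
\end{proof}

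\subsection{From separated sets to homomorphisms}

Call a vertex of a directed graph \emph{aperiodic} if it lies on closed walks of lengths $p$ and $p+1$, for some $p \geq 1$. If $(x,y,z)$ is a fork of~$Q$, then $x$ is aperiodic in $(Q, \not\leq)$, as witnessed by the walks
$$x \to y \to x \qquad \text{and} \qquad x \to z \to y \to x.$$
The following is a continuous form of a construction known for Borel functions (see~\cite{gh}).

\begin{lemma}\label{lem:hom}
Let $G$ be a directed graph with an aperiodic vertex. There is some $r \geq 1$ such that, for every $r$-separated clopen set~$M$, there is a local map~$F$ with values in~$G$ satisfying the following.
\begin{itemize}
\item[(1)] If $k \geq r$, the sets $t, St, \dots, S^kt$ all decide~$M$, and $M(S^kt) = 1$, then $t$ decides~$F$.
\item[(2)] If $F(X)$ and $F(SX)$ are defined, then $F(X) \to F(SX)$.
\end{itemize}
\end{lemma}
\begin{proof}
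Let $u$ lie on closed walks of lengths $p$ and $p+1$, and let $r = p^2$. Write the first walk as $u = c_0 \to c_1 \to \cdots \to c_p = u$, with indices read modulo~$p$. For every $j < p$ there is a closed walk at~$u$ of length $r - j$. This is clear for $j = 0$, and otherwise $r - j = (p-j)(p+1) + (j-1)p$. Continuing along $c_0, \dots, c_j$, we obtain a walk of length~$r$,
$$u = w^j_0 \to w^j_1 \to \cdots \to w^j_r = c_j.$$

We define $F(X)$ exactly when $S^kX \in M$ for some $k \geq r$. Let $d = d(X)$ be the least positive integer such that $S^dX \in M$. If $d \geq r$, let $F(X) = c_{r-d}$. If $d < r$, let $Y = S^dX$. Then $d(Y)$ exists and is at most $k - d$. Let $j < p$ be congruent to $r - d(Y)$, and let $F(X) = w^j_{r-d}$. Only the values of~$M$ at $X, \dots, S^kX$ are used, so this defines a local map satisfying~(1).

For (2), there are three cases.

\textbf{Case 1: $d > r$.} Then $d(SX) = d - 1 \geq r$, so $F(X) = c_{r-d}$ and $F(SX) = c_{r-d+1}$.

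\textbf{Case 2: $1 < d \leq r$.} Then $d(SX) = d-1 < r$, so $F(SX) = w^j_{r-d+1}$, where $j$ is computed from $Y = S^dX$. Moreover $F(X) = w^j_{r-d}$. This also holds for $d = r$, because $c_0 = w^j_0$.

\textbf{Case 3: $d = 1$.} Then $Y = SX$ belongs to~$M$, so $d(Y) > r$ by separation. Hence $F(SX) = c_j = w^j_r$, while $F(X) = w^j_{r-1}$.
\end{proof}

\section{Largeness along a well-order}\label{sec:largeness}

Fix a well-order $(A, \prec)$ with $A \subseteq \NN$, and a $\Sigma^0_1$ formula $\varphi(n, P)$, possibly with parameters. We use a pairing function such that $a \leq \pair{a}{n}$. A \emph{$\varphi$-hierarchy along~$A$} is a set $H \subseteq A \times \NN$ such that for all $a \in A$ and $n \in \NN$,
$$\pair{a}{n} \in H \iff \varphi(n, H_{\prec a}), \qquad \text{where } H_{\prec a} = \{\pair{b}{m} \in H : b \prec a\}.$$
Over $\RCA$, the existence of all such hierarchies is equivalent to $\ATR$, since it suffices to iterate the Turing jump (see~\cite[Sections V.2 and VIII.3]{simpson}). By the normal form theorem, we may write $\varphi(n,P)$ as $\exists w\, \theta(n, P \uh w)$, where $\theta$ is bounded and $P \uh w$ is the characteristic string of~$P$ below~$w$.

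Adjoin a new least element~$\zero$ to~$A$. We use the fundamental sequences obtained by taking the code of an element as its norm.

\begin{definition}
For $a \in A \cup \{\zero\}$ and $x \in \NN$, let $\{a\}(x)$ be the $\prec$-greatest $b \in A$ such that $b \prec a$ and $b < x$, or $\zero$ if there is none. A finite set $\{s_0 < \dots < s_{k-1}\}$ is \emph{$a$-large} if the sequence $a_0 = a$, $a_{l+1} = \{a_l\}(s_l)$ satisfies $a_k = \zero$.
\end{definition}

This sequence decreases strictly until it reaches~$\zero$. As $A$ is well-ordered, every infinite set has an $a$-large initial segment.

\subsection{Hardy-like approximation}

Fix $r \geq 1$. For a finite set~$s$, we define a guess $V(s,i) \in \{0,1\}$ for ``$i \in H$'', together with a candidate witness $W(s,i) \in \NN \cup \{\infty\}$. A witness is accepted only if it is unchanged by the next $r$~shifts.

\begin{definition}\label{def:approx}
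If $s = \emptyset$ or $i \notin A \times \NN$, let $V(s,i) = 0$ and $W(s,i) = \infty$. Otherwise, write $i = \pair{a}{n}$ and let
$$P(s,a) = \{\pair{b}{m} \in A \times \NN : b \prec a \text{ and } V(Ss, \pair{b}{m}) = 1\}.$$
\begin{itemize}
\item[(1)] $W(s,i)$ is the least $w < s_0$ such that $\theta(n, P(s,a) \uh w)$, or $\infty$ if there is none.
\item[(2)] $V(s,i) = 1$ iff $W(s,i) = W(Ss,i) = \dots = W(S^rs,i) < \infty$.
\end{itemize}
\end{definition}

This is a recursion on~$|s|$ which only involves indices up to $\max(i, \max s)$. The functions $V$ and $W$ are therefore primitive recursive in the parameters.

The recursion branches over many lower levels and many shifts. The next proposition bounds all the branches by the canonical descent along
$$s^* = \{s_{l(r+1)+r} : l(r+1)+r < |s|\}.$$
It plays the role of the optimal growth theorem of~\cite{lp}. Its proof is simpler, because our fundamental sequences are monotone in~$a$.

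\begin{proposition}\label{prop:stable}
Let $a \in A$ and suppose that $s^*$ is $a$-large. For every $t \sqsupseteq s$ and every~$n$, we have $V(t,\pair{a}{n}) = V(s,\pair{a}{n})$ and $W(t,\pair{a}{n}) = W(s,\pair{a}{n})$.
\end{proposition}
\begin{proof}
Let $q = |s^*|$, $a_0 = a$ and $a_{l+1} = \{a_l\}(s_{l(r+1)+r})$, so that $a_q = \zero$. We prove the following $\Pi^0_1$ statement by downward induction on $l \leq q$:
\begin{quote}
For all $k \leq l(r+1)$, all $b \in A$ with $b \preceq a_l$ and all~$m$, each of $V$ and~$W$ takes the same value at $(S^ks, \pair{b}{m})$ and at $(S^kt, \pair{b}{m})$.
\end{quote}
For $l = q$, there is no such~$b$. Let $l < q$, assume the statement for $l+1$, and fix $k, b, m$ as above and $j \leq r$. As $k + j \leq l(r+1)+r < |s|$, the sets $S^{k+j}s$ and $S^{k+j}t$ have the same minimum~$s_{k+j}$. The value $W(S^{k+j}s, \pair{b}{m})$ is computed from this minimum and from the values $V(S^{k+j+1}s, \pair{c}{m'})$ with $c \prec b$ and $\pair{c}{m'} < s_{k+j}$, and likewise for~$t$.

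Any such~$c$ satisfies $c \prec a_l$ and $c < s_{l(r+1)+r}$, hence $c \preceq a_{l+1}$. Moreover $k+j+1 \leq (l+1)(r+1)$. By the induction hypothesis,
$$W(S^{k+j}s, \pair{b}{m}) = W(S^{k+j}t, \pair{b}{m}) \quad \text{for all } j \leq r.$$
By Definition~\ref{def:approx}(2), the statement holds for~$l$. The case $l = 0$ gives the proposition.
\end{proof}

We thus obtain total local maps $V(\cdot, i)$ and $W(\cdot, i)$, uniformly in~$i$: for $i = \pair{a}{n}$ with $a \in A$, declare that $s$ decides them when $s^*$ is $a$-large. For the other indices they are constant. Each clause of Definition~\ref{def:approx} involves finitely many values, so both clauses remain true with an infinite set in place of~$s$.

\subsection{Coding theorem}

\begin{theorem}[Coding]\label{thm:coding}
For every $r \geq 1$, there is an $r$-separated clopen set~$M$ such that, if some infinite set~$X$ has no shift $S^kX$ in~$M$, then there is a $\varphi$-hierarchy along~$A$.
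\end{theorem}
\begin{proof}
Define clopen sets by
\begin{align*}
X \in E_{2i} &\iff V(X,i) = 0 \text{ and } V(SX,i) = 1,\\
X \in E_{2i+1} &\iff V(X,i) = 1 \text{ and } V(SX,i) = 0.
\end{align*}
We check that they are $r$-separated. Write $W_k = W(S^kX,i)$, and let $1 \leq j \leq r$. If $X \in E_{2i}$, then $W_0 \neq W_1 = \dots = W_{r+1}$. So $W_j = W_{j+1}$, which excludes $S^jX \in E_{2i}$. If $X \in E_{2i+1}$, then $W_r \neq W_{r+1}$. So $V(S^jX,i) = 0$, which excludes $S^jX \in E_{2i+1}$.

Let $M$ be given by Lemma~\ref{lem:merging}, and suppose that $X$ has no shift in~$M$. Then $S^kX \notin E_{2i} \cup E_{2i+1}$ for all $k \geq r(2i+2)$, so $V(S^kX,i)$ is constant for these~$k$. By $\Delta^0_1$ comprehension, let
$$H = \{ i : V(S^{r(2i+2)}X, i) = 1 \}.$$
Fix $i = \pair{a}{n}$ with $a \in A$. For every~$w$ and all sufficiently large~$k$,
\begin{equation}\label{eq:agree}
x_k > w \quad \text{and} \quad P(S^kX,a) \uh w = H_{\prec a} \uh w.
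\end{equation}

Suppose that $\varphi(n, H_{\prec a})$ holds, and let $w$ be least such that $\theta(n, H_{\prec a} \uh w)$. By~\eqref{eq:agree}, $W(S^kX,i) = w$ for all large~$k$. Hence $V(S^kX,i) = 1$ for all large~$k$, and $i \in H$.

Conversely, suppose that $i \in H$. As $r \geq 1$, we have $W(S^kX,i) = W(S^{k+1}X,i) < \infty$ for all large~$k$, so these values are eventually equal to a single integer~$w$. Then $\theta(n, P(S^kX,a) \uh w)$ holds for all large~$k$, and \eqref{eq:agree} yields $\varphi(n, H_{\prec a})$.

Thus $H$ is a $\varphi$-hierarchy along~$A$.
\end{proof}

In particular, the clopen Ramsey theorem keeps its full strength when homogeneity is required only for the shifts of a set.

\begin{corollary}
Over $\RCA$, $\ATR$ is equivalent to the following statement: for every clopen set~$M$, there is an infinite set whose shifts are all in~$M$ or all outside~$M$.
\end{corollary}
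\begin{proof}
The statement follows from the clopen Ramsey theorem. For the converse, apply it to the set~$M$ of Theorem~\ref{thm:coding} with $r = 1$. Separation rules out the first alternative.
\end{proof}

\section{Better quasi-orders}\label{sec:bqo}

\subsection{Lower bounds}

Lemma~\ref{lem:barrier}(2) relies on compactness. We therefore start by deriving $\ACA$, with a direct analysis of the tree~$T_F$.

\begin{proposition}\label{prop:aca}
If $\NH(G)$ holds for some directed graph~$G$ with an aperiodic vertex, then $\ACA$ holds.
\end{proposition}
\begin{proof}
Let $e : \NN \to \NN$ be injective. It suffices to show that its range exists~\cite[Lemma III.1.3]{simpson}. Let $r$ be given by Lemma~\ref{lem:hom}. Put $X \in E_i$ iff $e(m) = i$ for some $m \in [x_0, x_1)$. These sets are decided by every set of size~$2$, and they are $r$-separated because $e$ is injective. Let $M$ be given by Lemma~\ref{lem:merging}, and $F$ by Lemma~\ref{lem:hom}.

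If $T_F$ had no infinite path, then Lemmas~\ref{lem:barrier}(1) and~\ref{lem:hom}(2) would give a homomorphism from a barrier to~$G$. So $T_F$ has an infinite path~$X$. We claim that
$$e(m) = i \implies m < x_{r(i+2)},$$
from which the range of~$e$ exists by $\Delta^0_1$ comprehension.

Suppose that $e(m) = i$ and $m \geq x_{r(i+2)}$. By definition of~$T_F$, there is a set~$t$ of size $m + ri + 2r + 2$ which does not decide~$F$ and satisfies $t_j \leq x_j$ for all $j < |t|$. We have $t_{r(i+2)} \leq m < \max t$. So there is an~$n$ with $r(i+2) \leq n \leq m$ and $t_n \leq m < t_{n+1}$.

Let $Y \sqsupseteq t$ be infinite. Then $S^nY \in E_i$, so Lemma~\ref{lem:merging} gives some~$k$ with $r \leq k \leq m + ri$ and $S^kY \in M$. The sets $t, St, \dots, S^kt$ have at least $2r+2$ elements, so they decide~$M$. By Lemma~\ref{lem:hom}(1), $t$ decides~$F$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:atr}
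If $\NH(G)$ holds for some directed graph~$G$ with an aperiodic vertex, then $\ATR$ holds. In particular, $\ATR$ holds if some bqo has a fork.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:aca}, we may argue in $\ACA$. Fix a well-order~$A$ and a $\Sigma^0_1$ formula~$\varphi$. Let $r$ be given by Lemma~\ref{lem:hom}, let $M$ be given by Theorem~\ref{thm:coding}, and let $F$ be the local map which Lemma~\ref{lem:hom} associates with~$M$.

If $F$ were total, then by Lemma~\ref{lem:barrier} it would restrict to a homomorphism from a barrier to~$G$. So $F(X)$ is undefined for some~$X$. By Lemma~\ref{lem:hom}(1), $S^kX \notin M$ for all $k \geq r$. Theorem~\ref{thm:coding}, applied to $S^rX$, gives a $\varphi$-hierarchy along~$A$.
\end{proof}

\subsection{Provable instances}

For barriers, the next proposition is essentially due to Marcone~\cite{marcone05} in the case of two elements, and to Freund, Marcone, Pakhomov and Sold\`a~\cite{fmps} in general. We include a proof, which applies to all blocks. Well-founded means that there is no infinite strictly descending sequence.

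\begin{proposition}\label{prop:nofork}
If $Q$ is well-founded and has no fork, then no block admits a homomorphism to $(Q, \not\leq)$.
\end{proposition}
\begin{proof}
Let $f$ be such a homomorphism, defined on a block~$B$ on~$U$. Call a value of~$f$ \emph{minimal} if no value of~$f$ is strictly below it. There is some $s \in B$ with $f(s)$ minimal, since otherwise a repeated search through~$B$ would produce a descending sequence. Let
$$Z = \{ n \in U : n > \max s \}, \qquad X = s \cup Z, \qquad Y = s \cup SZ.$$
We show by $\Pi^0_1$ induction on~$j$ that $f(S^jX)$ and $f(S^jY)$ are minimal and equivalent. This holds for $j = 0$.

Assume it for~$j$, and let $x = f(S^jX)$, $y = f(S^{j+1}X)$ and $y' = f(S^{j+1}Y)$. We have $x \not\leq y$ and $x \not\leq y'$, so by minimality $x$ is incomparable with both $y$ and~$y'$. As there is no fork, $y$ and $y'$ are equivalent. Suppose that some value~$z$ is strictly below~$y$. Then $x \not\leq z$, so $x$ is incomparable with~$z$ by minimality, and $(x,z,y)$ is a fork. Hence $y$ and $y'$ are minimal.

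For $j = |s|$, we obtain $f(Z) \leq f(SZ)$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:periodic}
If a block admits a homomorphism to a finite directed graph~$G$, then $G$ has an aperiodic vertex.
\end{proposition}
\begin{proof}
Let $f : B \to G$ be a homomorphism. For a vertex~$v$, let $R(v)$ be the set of vertices reachable from~$v$ by a walk, possibly of length~$0$. By the $\Sigma^0_1$ least number principle, choose $s \in B$ such that $|R(f(s))|$ is least. Define $X, Y, Z$ from~$s$ as in the previous proof. The shifts of $Y$ and of~$X$ give walks from $f(s)$ to $f(SZ)$ of lengths $|s|$ and $|s|+1$. In particular $R(f(SZ)) \subseteq R(f(s))$, and equality holds by the choice of~$s$. So there is a walk from $f(SZ)$ back to~$f(s)$. Appending it to the two walks shows that $f(s)$ is aperiodic.
\end{proof}

\subsection{Equivalences}

It remains to put the lower bounds and the provable instances together.

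\begin{repB}[$\RCA$]
If $\ATR$ fails, then a quasi-order is a bqo iff it is well-founded and has no fork.
\end{repB}
\begin{proof}
A bqo is well-founded, because a descending sequence is a homomorphism from the barrier of singletons to $(Q, \not\leq)$. It has no fork by Theorem~\ref{thm:atr}. The converse is Proposition~\ref{prop:nofork}.
\end{proof}

\begin{repA}
The following are equivalent over $\RCA$.
\begin{itemize}
\item[(1)] $\ATR$.
\item[(2)] $\three$ is a bqo.
\item[(3)] $1 \oplus 2$ is a bqo.
\item[(4)] The disjoint union of two bqos is a bqo.
\item[(5)] The product of two bqos is a bqo.
\end{itemize}
\end{repA}
\begin{proof}
The implications from (1) to (4) and~(5) are classical. Let $f$ be a homomorphism from a barrier~$B$ on~$U$ to $(Q, \not\leq)$. If $Q$ is the disjoint union of $Q_0$ and~$Q_1$, color $X \subseteq U$ by the index~$i$ such that $f(X) \in Q_i$. If $Q = Q_0 \times Q_1$, color $X$ by the least~$i$ such that $f(X)_i \not\leq f(SX)_i$. By the clopen Ramsey theorem, which is provable in $\ATR$, there is an infinite $U' \subseteq U$ whose infinite subsets all have the same color~$i$. The elements of~$B$ included in~$U'$ form a barrier which admits a homomorphism to $(Q_i, \not\leq)$. So $Q_i$ is not a bqo.

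By Proposition~\ref{prop:nofork}, every partial order with at most two elements is a bqo. Hence (4) implies both (2) and~(3). Likewise (5) implies~(2), since the square of the two-element antichain contains~$\three$. Finally, $\three$ and $1 \oplus 2$ have forks, so each of (2) and~(3) implies (1) by Theorem~\ref{thm:atr}.
\end{proof}

\begin{corollary}\label{cor:digraphs}
Let $G$ be a fixed finite directed graph without loops. If $G$ has an aperiodic vertex, then $\NH(G)$ is equivalent to $\ATR$ over $\RCA$. Otherwise, $\NH(G)$ is provable in $\RCA$.
\end{corollary}
\begin{proof}
Given a map~$f$ from a barrier to~$G$, the clopen Ramsey theorem yields some~$X$ with $f(X) = f(SX)$. As $G$ has no loop, $\ATR$ proves $\NH(G)$. The rest is Theorem~\ref{thm:atr} and Proposition~\ref{prop:periodic}.
\end{proof}

\begin{corollary}\label{cor:higman}
Over $\RCA$, the statement ``if $Q$ is a bqo, then the finite sequences over~$Q$ form a bqo under embeddability'' implies $\ATR$.
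\end{corollary}
\begin{proof}
The antichain $\{a,b\}$ is a bqo, and the sequences $a$, $b$, $bb$ form a fork. Apply Theorem~\ref{thm:atr}.
\end{proof}

\begin{corollary}[$\RCA$]\label{cor:blocks}
A quasi-order~$Q$ is a bqo iff no block admits a homomorphism to $(Q, \not\leq)$.
\end{corollary}
\begin{proof}
One direction holds because barriers are blocks. For the other, let $Q$ be a bqo. If $Q$ has no fork, apply Proposition~\ref{prop:nofork}. Otherwise $\ACA$ holds by Proposition~\ref{prop:aca}. After identifying $U$ with~$\NN$, a homomorphism from a block on~$U$ defines a total local map. Lemma~\ref{lem:barrier} would then turn it into a homomorphism from a barrier, which is impossible.
\end{proof}

\end{document}
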